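\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\dom}{\mathrm{dom}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\algrule}{\par\noindent\rule[0.5ex]{1\columnwidth}{1pt}\par}

\begin{document}
\title{A parameter-free bundle method that adapts to\\ every modulus of smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper presents a parameter-free bundle method for convex composite optimization that fits a whole metric, rather than a scalar stepsize, to the instance. The smoothness of the black-box term is measured by an arbitrary convex, possibly anisotropic, bound $\omega$ on its second differences. We identify explicit numbers $e_1,e_2,\ldots$, obtained by restricting $\omega$ to subspaces of small codimension, that govern the oracle complexity. Without knowing $\omega$, our method finds an $\eps$-solution in ${\cal O}(\sum_k[\log_2^+(12e_k/\eps)]^2)$ oracle calls plus a logarithmic term, whereas no deterministic method can guarantee an error below $e_k/512$ with fewer than $k/2$ calls. As a consequence, this one method matches every polynomial rate that a method designed for $\omega$ can attain, with constants independent of $\omega$ and of the dimension. For example, it solves $l_1$ regression and hinge-loss problems with ${\cal O}(\eps^{-1})$ black-box subgradients instead of the usual ${\cal O}(\eps^{-2})$.
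\end{abstract}

\section{Introduction}

Let $f:\R^n\to\R$ be a convex function given by a first-order oracle, let $h:\R^n\to\R\cup\{+\infty\}$ be a known proper closed convex function, and consider
\begin{equation}\label{eq:prob}
\phi_*:=\min\{\phi(x):=f(x)+h(x):x\in\R^n\}.
\end{equation}
Monteiro and Zhang \cite{MZ} study the hybrid class of such problems, defined by
\begin{equation}\label{eq:hybrid}
\|f'(u)-f'(v)\|\le 2M_f+L_f\|u-v\|,
\end{equation}
and design proximal bundle methods whose stepsizes adapt to the instance without knowledge of $(M_f,L_f)$. These two scalars describe only the worst direction of $f$. The goal of this paper is to determine how fast $f$ can be minimized when its smoothness varies arbitrarily with the direction, and to reach that speed with one method that is told nothing about it.

{\it Literature review on bundle methods.}
Let $R$ bound the distance from the initial point to the solution set. For Lipschitz problems, the classical proximal bundle method needs ${\cal O}(\eps^{-3})$ iterations with a fixed stepsize and ${\cal O}(\eps^{-2})$ with a tuned one \cite{Kiwiel,DG}. The variants in \cite{LM21,LM24,MZ} achieve $\tilde{\cal O}(\eps^{-2})$ for a wide range of stepsizes. The level method \cite{LNN} and its accelerated versions \cite{Lan} are optimal for nonsmooth and for H\"older smooth problems, respectively, as is the universal method of \cite{Nes15}. Recent bundle methods adapt to unknown H\"older smoothness, quadratic growth, or a finite number of smooth pieces \cite{JTZ,LZ,LiaoZheng}. All these guarantees measure smoothness in one norm fixed in advance. Variable-metric bundle methods \cite{BGLS,LS} and Shor's space dilation methods \cite{Shor} were introduced to overcome this restriction. To our knowledge, they are not known to improve on the dimension-free bounds of fixed-metric methods.

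{\it Main contribution.}
We call $\omega$ a modulus of $f$ if it is an even convex function that vanishes at the origin and satisfies
\begin{equation}\label{eq:mod}
f(x+d)+f(x-d)-2f(x)\le\omega(d).
\end{equation}
Lipschitz continuity, H\"older smoothness with respect to any norm, and any sum of such conditions are special cases. For $k\ge1$, define
\begin{equation}\label{def:ek}
e_k=e_k(\omega,R):=k\cdot\min_{\mathrm{codim}\,{\cal V}<k}\ \max\left\{\omega(d):d\in{\cal V},\ \|d\|\le Rk^{-3/2}\right\},
\end{equation}
where ${\cal V}$ ranges over subspaces of $\R^n$. With ${\cal V}=\R^n$, this formula produces the classical rates $M_fR/\sqrt k$ and $L_fR^2/k^2$. The minimum over ${\cal V}$ discards the worst $k-1$ directions. We prove three results.

First, we describe a space dilation bundle method, called SDB, which takes only $(x_0,R,\eps)$ as input and returns an $\eps$-solution after ${\cal O}(\sum_k[\log_2^+(12e_k/\eps)]^2)$ oracle calls plus a logarithmic term. This bound holds for every convex $f$ and for all of its moduli at once (Theorem~\ref{thm:upper}).

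Second, no deterministic method, even one that knows $\omega$, can guarantee an error smaller than $e_k/512$ with fewer than $k/2$ calls (Theorem~\ref{thm:lower}). Hence the numbers $e_k$ determine the polynomial rates attainable on each class, and SDB attains all of them. For rates that are not polynomial, SDB is optimal up to a squared logarithm and a constant factor in the accuracy (Corollary~\ref{cor:opt}).

Third, these results yield faster black-box rates for familiar problems. For a sum of Lipschitz functions of linear forms, such as the $l_1$ test problem of \cite{MZ} or the hinge loss, SDB needs ${\cal O}(\eps^{-1})$ oracle calls. This is the rate of Nesterov's smoothing technique \cite{Nes05}, which requires a formula for $f$. The black-box guarantees quoted above give ${\cal O}(\eps^{-2})$. We also describe a variant that uses $\phi_*$ in place of $R$ and adapts to the growth of $\phi$.

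{\it Other related methods.}
The connection between the complexity of Lipschitz problems and shattering dimensions is studied in \cite{SS,BGMM}. Those works treat non-Euclidean feasible sets, which we do not, and take the set of possible subgradients as part of the problem description. Full-matrix AdaGrad \cite{DHS} adapts to the subgradients, but its general guarantee is still of order $\eps^{-2}$. For smooth functions, faster rates under eigenvalue decay of the Hessian appear in \cite{LZXYF}, and cutting-plane centers are combined with gradient steps in \cite{BL}.

SDB draws on several known ideas. Its metric update is the dilation along a difference of subgradients in Shor's $r$-algorithm \cite{Shor}. Its query points are convex combinations as in \cite{Lan}. Its centers come from a regularized form of the inscribed ellipsoid method \cite{TKE,Kha}; a Euclidean regularization of the volumetric barrier is used in \cite{LSW}. Log-determinant potentials are standard in online learning \cite{CCG}. Our lower bound uses the resisting oracle of \cite{NY,GN}, together with a one-sided smoothing of the maximum that loses no logarithmic factor.

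{\it Organization of the paper.}
\S\ref{sec:problem} states the assumptions and motivates the method. \S\ref{sec:alg} presents SDB, the main results, and some special cases. \S\ref{sec:upper} proves the upper bound, and \S\ref{sec:lower} proves the lower bound and the optimality of SDB. \S\ref{sec:star} treats the case where $\phi_*$ is known. \S\ref{sec:conc} discusses limitations and open questions.

\subsection{Basic definitions and notation}

We write $\|\cdot\|$ for the Euclidean norm, $B(c,R)$ for the closed ball with center $c$ and radius $R$, and $\log_2^+t:=\log_2\max\{t,1\}$. The singular values of a matrix $A$ are $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$, extended by zeros. For a positive definite matrix $H$, let $\|u\|_H:=\inner{u}{Hu}^{1/2}$. For a positive definite $\Sigma$, the ellipsoid
\[
{\cal E}(z,\Sigma):=\{u:\|u-z\|_{\Sigma^{-1}}\le1\}
\]
lies in the half-space $\{u:\inner gu\le\beta\}$ if and only if $\inner gz+\|g\|_\Sigma\le\beta$. As in \cite{MZ}, a bundle is a closed convex function $\Gamma\le\phi$, and
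\[
\ell_\phi(\cdot;x):=f(x)+\inner{f'(x)}{\cdot-x}+h(\cdot).
\]

\section{Main problem and motivation}\label{sec:problem}

We first fix the setting and the function classes, and then explain the idea behind the method.

\subsection{Main problem}

Problem \eqref{eq:prob} is considered under the following conditions:
\begin{itemize}
\item[(A1)] $h$ is proper, closed and convex, the solution set $X^*$ is nonempty, and a point $x_0\in\dom h$ and a scalar $R>0$ with $\mathrm{dist}(x_0,X^*)\le R$ are given;
\item[(A2)] $f:\R^n\to\R$ is convex, and one oracle call at $x$ returns $f(x)$ and some $f'(x)\in\partial f(x)$.
\end{itemize}
We also assume that, for an affine function ${\cal A}$, one can minimize ${\cal A}+h$ over a ball and project onto a level set of ${\cal A}+h$ in a norm $\|\cdot\|_H$. These operations involve no oracle calls.

\begin{definition}
A \emph{modulus} is an even convex function $\omega:\R^n\to[0,\infty)$ with $\omega(0)=0$. It is a modulus of $f$ on a set $U$ if \eqref{eq:mod} holds for all $x\in U$ and $d\in\R^n$. The class of convex functions having the modulus $\omega$ on $\R^n$ is denoted by ${\cal F}(\omega)$. A modulus is \emph{admissible} if $\omega(\lambda d)\le4\lambda^2\omega(d)$ for all $\lambda\ge1$ and all $d$.
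\end{definition}

A few comments are in order. First, if $\dom h$ is bounded, then its diameter can serve as $R$. Second, the left side of \eqref{eq:mod} is even and convex in $d$, so its supremum over a bounded set $U$ is a modulus. Thus every convex $f$ has a smallest modulus on $U$. Third, admissibility is needed only for the lower bound, and it holds for the smallest modulus of $f$ on $\R^n$ whenever that is finite. Indeed, for an integer $j\ge1$, a second difference with step $jd$ is a sum of $j^2$ second differences with step $d$, and $\omega(\lambda d)\le\omega(\lceil\lambda\rceil d)$. Fourth, since $f(x-d)\ge f(x)-\inner{f'(x)}d$, inequality \eqref{eq:mod} implies
\begin{equation}\label{eq:breg}
f(x+d)-f(x)-\inner{f'(x)}d\le\omega(d)\qquad\forall x\in U,\ d\in\R^n.
\end{equation}
Finally, the minimum in \eqref{def:ek} is attained by compactness, and $e_k=0$ for $k>n$. From $\omega(\theta d)\le\theta\omega(d)$ for $\theta\in[0,1]$ we obtain
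\begin{equation}\label{eq:mono}
e_k\le e_1=\max_{\|d\|\le R}\omega(d),\qquad e_k(\omega,\theta R)\le\theta\, e_k(\omega,R)\quad\forall\theta\in(0,1].
\end{equation}

\subsection{Motivation for this work}

Let $y$ be the incumbent, let $z$ be a guess of a solution $x^*$, and set $x=(1-\alpha)y+\alpha z$ for a small $\alpha>0$. Consider the projection $x^+$ of $x$, in a norm $\|\cdot\|_H$, onto a level set of a bundle slightly below $\phi(y)$. One of three things happens.
\begin{itemize}
\item[i)] The point $x^+$ is far from $x$. The level set contains $(1-\alpha)y+\alpha x^*$ unless $y$ is already good. We therefore obtain a half-space through $z$ that contains the whole ellipsoid ${\cal E}(x^*,H^{-1})$.
\item[ii)] The point $x^+$ is close to $x$ and improves on $y$.
\item[iii)] The point $x^+$ is close to $x$ but does not improve on $y$. Then $f$ bends sharply over a step that $H$ regards as short.
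\end{itemize}
A scalar stepsize can respond to iii) only by shortening steps in all directions. We instead enlarge $H$ along $f'(x^+)-f'(x)$ only. The numbers $e_k$ limit how often this can happen.

The difficulty is that $\|x^*-x_0\|_H$ may become huge, so the usual prox analysis no longer bounds the number of steps of type i). To avoid this, we take $z$ to be the center of an ellipsoid that lies in all the half-spaces found so far and minimizes
\begin{equation}\label{def:Psi}
\Psi(z,\Sigma):=\frac{\|z-c\|^2}{2s^2}+\frac12\left[\tr\frac{\Sigma}{s^2}-n-\ln\det\frac{\Sigma}{s^2}\right].
\end{equation}
Here $c$ is the prox center and $s>0$ is a scale. The first term is the usual prox term. The bracket is nonnegative and vanishes at $\Sigma=s^2I$. Each step of type i) raises the minimum of $\Psi$ by an absolute constant, while $\Psi(x^*,H^{-1})$ depends on $H$ only logarithmically. For a polyhedron $P$, we write
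\[
v(P):=\inf\{\Psi(z,\Sigma):{\cal E}(z,\Sigma)\subset P\},\qquad\inf\emptyset:=+\infty.
\]

\section{Main algorithm}\label{sec:alg}

This section states SDB and its complexity, and then works out some special cases.

\subsection{The method and its complexity}

The core of SDB is the following gap reduction procedure.

\algrule
\noindent $y=\mathrm{Reduce}(c,R,y,\Delta)$
\algrule
\noindent\textbf{Input:} $c\in\dom h$, $R>0$, $y\in\dom h\cap B(c,3R)$, and $\Delta>0$.
\begin{itemize}
\item[0.] set $\bar\phi=\phi(y)$ and $N=1$;
\item[1.] \textbf{(starting a cycle)} set
\[
\alpha=\frac1{3N},\qquad s=\frac R{\sqrt N},\qquad\delta=\frac{\alpha\Delta}4,\qquad H=\frac{I}{s^2},\qquad P=\R^n;
\]
\item[2.] \textbf{(computing the center)} if $v(P)=+\infty$, output $y$ and \textbf{stop}; otherwise find ${\cal E}(z,\Sigma)\subset P$ with $\Psi(z,\Sigma)\le v(P)+1/100$; if $\Psi(z,\Sigma)>2N$, output $y$ and \textbf{stop};
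\item[3.] \textbf{(projecting)} call the oracle at $x=(1-\alpha)y+\alpha z$, choose a bundle $\Gamma\ge\ell_\phi(\cdot;x)$, and let
\[
{\cal L}=\{u:\Gamma(u)\le\phi(y)-2\delta\};
\]
if ${\cal L}=\emptyset$, output $y$ and \textbf{stop}; otherwise let $x^+$ be the point of ${\cal L}$ closest to $x$ in $\|\cdot\|_H$, and set $d=x^+-x$;
\item[4.] \textbf{if} $\|d\|_H>\alpha$, perform a \textbf{null update}: set $P\leftarrow P\cap\{u:\inner{Hd}{u-z}\ge0\}$ and go to step 2;
\item[5.] call the oracle at $x^+$;
\begin{itemize}
\item[5.a] \textbf{if} $\phi(x^+)\le\phi(y)-\delta$, perform a \textbf{serious update}: set $y\leftarrow x^+$; if $\phi(y)\le\bar\phi-\Delta/2$, output $y$ and \textbf{stop}; otherwise go to step 2;
\item[5.b] \textbf{else} perform a \textbf{dilation}: with $\xi=f'(x^+)-f'(x)$, set
\begin{equation}\label{eq:dil}
H\leftarrow H+\frac{8\,\xi\xi^T}{\|\xi\|_{H^{-1}}^2};
\end{equation}
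if this is the $N$-th dilation of the cycle, set $N\leftarrow2N$ and go to step 1; otherwise go to step 2.
\end{itemize}
\end{itemize}
\algrule

The method applies this procedure with decreasing values of $\Delta$.

\algrule
\noindent $y=\mathrm{SDB}(x_0,R,\eps)$
\algrule
\begin{itemize}
\item[0.] set $y=x_0$ and $\Delta_0=\phi(x_0)-\min\{\ell_\phi(u;x_0):u\in B(x_0,R)\}$, and let $J=\lceil\log_2^+(\Delta_0/\eps)\rceil$;
\item[1.] for $j=J,J-1,\ldots,1$, set $y\leftarrow\mathrm{Reduce}(x_0,R,y,2^j\eps)$;
\item[2.] output $y$.
\end{itemize}
\algrule

A cycle consists of the iterations between two executions of step 1 of Reduce, or between the last such execution and termination. Three features of the method deserve comment. First, the bundle may be the single cut $\ell_\phi(\cdot;x)$ or may contain any earlier cuts. Second, step 2 is a convex program in $(z,\Sigma^{1/2})$, with a log-determinant objective and second-order cone constraints, and it needs to be solved only to a constant accuracy. Third, the size of that program need not depend on $n$. Let $\Pi$ be the orthogonal projector onto the span of the normals defining $P$. Replacing $(z,\Sigma)$ by $(c+\Pi(z-c),\,\Pi\Sigma\Pi+s^2(I-\Pi))$ preserves feasibility and, by Fischer's determinant inequality, does not increase $\Psi$.

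Our first main result bounds the number of oracle calls of SDB.

\begin{theorem}\label{thm:upper}
Assume (A1) and (A2). Let $\omega$ be any modulus of $f$ on $B(x_0,3R)$, and define
\[
\Lambda(\eps):=\sum_{k=1}^n\left[\log_2^+\frac{12\,e_k(\omega,R)}{\eps}\right]^2.
\]
Then:
\begin{itemize}
\item[a)] SDB outputs a point $y$ with $\phi(y)-\phi_*\le\eps$ after at most $1+70J+140\Lambda(\eps)$ oracle calls;
\item[b)] if $h\equiv0$, the number of calls is at most $1+210\Lambda(\eps)$.
\end{itemize}
\end{theorem}

To state the matching lower bound, let $h\equiv0$ and consider the functions in ${\cal F}(\omega)$ that have a minimizer in $B(x_0,R)$. Let $\Err_T$ be the infimum, over deterministic methods making at most $T$ oracle calls, of the worst error $f(y)-\min f$ of the output $y$ over these functions and their oracles. The methods may depend on $(\omega,R,T)$, may query any point of $\R^n$, and may perform unlimited computation. Let $T^*(\eps):=\min\{T\ge0:\Err_T\le\eps\}$.

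\begin{theorem}\label{thm:lower}
If $\omega$ is admissible, then $\Err_T\ge e_k(\omega,R)/512$ whenever $0\le T<k/2$.
\end{theorem}

\begin{corollary}\label{cor:opt}
Let $\omega$ be admissible, let $h\equiv0$, and let $f\in{\cal F}(\omega)$ have a minimizer in $B(x_0,R)$. Then:
\begin{itemize}
\item[a)] if $\Err_T\le A(T+1)^{-p}$ for some $A,p>0$ and all $T\ge0$, then SDB makes at most
\[
1+2100\,p^2\,(6144A/\eps)^{1/p}
\]
oracle calls;
\item[b)] in all cases, SDB makes at most $1+420\,T^*(\eps/6144)\,[\log_2^+(12e_1/\eps)]^2$ oracle calls;
\item[c)] for every $p>0$, there is a constant $C_p$, depending only on $p$, such that
\[
C_p^{-1}\sup_{k\ge1}k^pe_k\le\sup_{T\ge0}\,(T+1)^p\,\Err_T\le C_p\sup_{k\ge1}k^pe_k.
\]
\end{itemize}
\end{corollary}

Statement a) says that knowing $\omega$ in advance cannot improve a polynomial rate by more than a constant factor. Statement c) identifies the polynomial rates that are attainable. We have not tried to optimize the constants.

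\subsection{Special cases}\label{sec:examples}

Comparison with an integral gives, for all $\beta\ge0$ and $p>0$,
\begin{equation}\label{eq:int}
\sum_{k\ge1}\left[\log_2^+(\beta k^{-p})\right]^2\le\int_0^\infty\left[\log_2^+(\beta t^{-p})\right]^2dt=\frac{2p^2\beta^{1/p}}{(\ln2)^2}\le5p^2\beta^{1/p}.
\end{equation}
Sums of two terms are handled by $[\log_2^+(a+b)]^2\le[\log_2^+(2a)]^2+[\log_2^+(2b)]^2$. The bounds below hold for every $h$ and omit the additive term ${\cal O}(1+J)$. SDB uses none of the data that appear in them, other than $R$ and $\eps$.

\begin{itemize}
\item \textbf{Hybrid problems.} If \eqref{eq:hybrid} holds on $\R^n$, then $\omega(d)=2M_f\|d\|+L_f\|d\|^2$ is a modulus of $f$, and $e_k\le2M_fRk^{-1/2}+L_fR^2k^{-2}$. We recover the optimal bound
\[
{\cal O}\left(M_f^2R^2/\eps^2+R\sqrt{L_f/\eps}\right).
\]

\item \textbf{Nonsmoothness with a decaying spectrum.} Let $f(x)=g(Ax)+q(x)$, where $g$ is convex and $M$-Lipschitz, and $q$ is convex with an $L$-Lipschitz gradient. Then $\omega(d)=2M\|Ad\|+L\|d\|^2$ is a modulus. Taking ${\cal V}$ orthogonal to the first $k-1$ right singular vectors of $A$ gives
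\[
e_k\le2M\sigma_k(A)Rk^{-1/2}+LR^2k^{-2}.
\]
If $\sigma_k(A)\le k^{-a}$ for some $a\ge0$, the bound is
\[
{\cal O}\left((1+a)^2(MR/\eps)^{2/(1+2a)}+R\sqrt{L/\eps}\right).
\]
If $A$ has rank $r$, it is ${\cal O}(r[\log_2^+(48M\|A\|R/\eps)]^2+R\sqrt{L/\eps})$. Thus the costs of the nonsmooth and smooth parts add, even though the oracle reveals only their sum.

\item \textbf{Sums of functions of linear forms.} Let $f(x)=\sum_if_i(\inner{a_i}x)$, where $a_i\ne0$ and each $f_i:\R\to\R$ is convex and $M_i$-Lipschitz. Set
\[
S=\sum_iM_i\|a_i\|,\qquad C=\frac1S\sum_i\frac{M_i}{\|a_i\|}a_ia_i^T.
\]
By the Cauchy--Schwarz inequality, the second difference of $f$ is at most $2\sum_iM_i|\inner{a_i}d|\le2S\inner d{Cd}^{1/2}$. Since $\tr C=1$, the $k$-th eigenvalue of $C$ is at most $1/k$. Hence
\begin{equation}\label{eq:erm}
e_k\le2SR/k,
\end{equation}
and SDB makes ${\cal O}(SR/\eps)$ calls, with no assumption on the spectrum. For $f(x)=\|Ax-b\|_1$, the constant $S$ is the sum of the norms of the rows of $A$. For an average of hinge losses with feature vectors in the unit ball, $S\le1$.
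\end{itemize}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

We analyze one call to Reduce. Throughout this section, $\omega$ is a modulus of $f$ on $B(c,3R)$ and $e_k=e_k(\omega,R)$. The first subsection bounds the length of a cycle and justifies the stopping tests. The second one bounds the number of cycles.

\subsection{Bounding cycle lengths}

The first lemma is a regularized version of the volume reduction property of inscribed ellipsoids \cite{TKE,Kha}.

\begin{lemma}\label{lem:cut}
Let $P$ be a polyhedron, let ${\cal E}(z,\Sigma)\subset P$ satisfy $\Psi(z,\Sigma)\le v(P)+1/100$, and let $P'=P\cap\{u:\inner w{u-z}\ge0\}$ with $w\ne0$. Then $v(P')\ge v(P)+0.107$.
\end{lemma}

\begin{proof}
Take any ${\cal E}(z',\Sigma')\subset P'$. By simultaneous diagonalization, $\Sigma=WW^T$ and $\Sigma'=WD^2W^T$, where $W$ is nonsingular and $D$ is diagonal with positive entries. Let $\rho$ be the smallest diagonal entry of $D$, and define
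\[
\bar z=\frac{z+z'}2,\qquad b=\frac{z'-z}2,\qquad\Sigma_1=W\left(\frac{I+D}2\right)^2W^T,\qquad\Sigma_2=WDW^T+bb^T.
\]

We first show that ${\cal E}(\bar z,\Sigma_i)\subset P$ for $i=1,2$. Let $\{u:\inner gu\le\beta\}$ contain $P$, and set $\tau=\beta-\inner g{\bar z}$. This half-space contains both given ellipsoids, so
\[
\tau+\inner gb\ge\|W^Tg\|,\qquad\tau-\inner gb\ge\|DW^Tg\|.
\]
Adding these inequalities gives $\tau\ge\|g\|_{\Sigma_1}$. Multiplying them gives
\[
\tau^2\ge\inner gb^2+\inner{W^Tg}{DW^Tg}=\|g\|_{\Sigma_2}^2.
\]
This proves the two inclusions.

Next, $\|\bar z-c\|^2+\|b\|^2$ is the average of $\|z-c\|^2$ and $\|z'-c\|^2$, and $D\preceq((I+D)/2)^2\preceq(I+D^2)/2$. Therefore
\begin{equation}\label{eq:quad}
\|\bar z-c\|^2+\tr\Sigma_i\le\frac12\left(\|z-c\|^2+\tr\Sigma\right)+\frac12\left(\|z'-c\|^2+\tr\Sigma'\right),\qquad i=1,2.
\end{equation}

Finally, $z$ is not an interior point of ${\cal E}(z',\Sigma')$, so $\|D^{-1}W^{-1}b\|\ge1/2$. With $G:=(\det\Sigma\,\det\Sigma')^{1/2}=\det(WDW^T)$, we have
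\[
\frac{\det\Sigma_1}G=\prod_l\frac{(1+D_{ll})^2}{4D_{ll}}\ge\frac{(1+\rho)^2}{4\rho},\qquad
\frac{\det\Sigma_2}G=1+\|D^{-1/2}W^{-1}b\|^2\ge1+\frac\rho4.
\]
The first ratio is at least $9/8$ if $\rho\le1/2$, and the second is at least $9/8$ if $\rho\ge1/2$. For the corresponding index $i$, relations \eqref{def:Psi} and \eqref{eq:quad} yield
\[
v(P)\le\Psi(\bar z,\Sigma_i)\le\frac12\left[\Psi(z,\Sigma)+\Psi(z',\Sigma')-\ln\frac98\right].
\]
Hence $\Psi(z',\Sigma')\ge v(P)+\ln(9/8)-1/100\ge v(P)+0.107$.
\end{proof}

The next result collects the basic facts about a cycle.

\begin{lemma}\label{lem:cycle}
In a cycle with parameter $N$, the following statements hold:
\begin{itemize}
\item[a)] each dilation is well defined and satisfies
\begin{equation}\label{eq:gapd}
\inner\xi d\ge f(x^+)-f(x)-\inner{f'(x)}d>\delta;
\end{equation}
\item[b)] $H$ is nondecreasing, $H\succeq I/s^2$, and $\det(s^2H)=9^i$ after $i$ dilations;
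\item[c)] all oracle calls are made in $B(c,3R)$, and $y\in\dom h\cap B(c,3R)$;
\item[d)] at most $35N$ oracle calls are made.
\end{itemize}
\end{lemma}

\begin{proof}
a) We have $\ell_\phi(x^+;x)\le\Gamma(x^+)\le\phi(y)-2\delta$, so $x^+\in\dom h$. At a dilation, $\phi(x^+)>\phi(y)-\delta$. Subtracting gives the second inequality in \eqref{eq:gapd}. The first one follows from $f(x)\ge f(x^+)-\inner{f'(x^+)}d$. In particular, $\xi\ne0$.

b) The update \eqref{eq:dil} adds a positive semidefinite matrix of rank one and multiplies the determinant by $9$.

c) When step 3 is reached, $\|z-c\|^2\le2s^2\Psi(z,\Sigma)\le4R^2$. If $y\in B(c,3R)$, then $\|x-c\|\le3R-\alpha R$. When step 5 is reached, $\|d\|\le s\|d\|_H\le\alpha R$, so $x^+\in B(c,3R)$. The statement follows by induction.

d) We have $v(\R^n)=0$, and $v(P)\le2N$ before each null update. By Lemma~\ref{lem:cut}, there are at most $1+2N/0.107\le20N$ null updates, and each takes one call. Each serious update lowers $\phi(y)$ by at least $\delta=\Delta/(12N)$, so there are at most $6N$ of them. There are at most $N$ dilations. Serious updates and dilations take two calls each, and a stop in step 3 takes one. The total is at most $20N+14N+1\le35N$.
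\end{proof}

We now show that each stopping test certifies progress.

\begin{lemma}\label{lem:cert}
Let $\bar x$ minimize $\phi$ over $B(c,R)$. The output $y$ of Reduce satisfies $\phi(y)\le\bar\phi$ and
\begin{equation}\label{eq:post}
\phi(y)\le\max\left\{\bar\phi-\frac\Delta2,\ \phi(\bar x)+\frac\Delta2\right\}.
\end{equation}
\end{lemma}

\begin{proof}
The value $\phi(y)$ never increases. Inequality \eqref{eq:post} is immediate for a stop in step 5.a. For a stop in step 3, it follows from $\phi(\bar x)\ge\Gamma(\bar x)>\phi(y)-2\delta$ and $2\delta\le\Delta/2$.

Suppose that Reduce stops in step 2 with $\phi(y)>\phi(\bar x)+\Delta/2$. Then this inequality holds throughout the last cycle. Consider a null update of that cycle, and let $u=(1-\alpha)y+\alpha\bar x$. By convexity,
\[
\Gamma(u)\le\phi(u)\le\phi(y)-\alpha\Delta/2=\phi(y)-2\delta,
\]
so $u\in{\cal L}$. The optimality condition of the projection gives $\inner{Hd}{u-x}\ge\|d\|_H^2$. Since $u-x=\alpha(\bar x-z)$ and $\|d\|_H>\alpha$, we obtain
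\[
\inner{Hd}{\bar x-z}>\|d\|_H=\|Hd\|_{H^{-1}}.
\]
Thus the new half-space contains ${\cal E}(\bar x,H^{-1})$.

As $H$ is nondecreasing, the final pair $(H,P)$ satisfies ${\cal E}(\bar x,H^{-1})\subset P$. The cycle has fewer than $N$ dilations, so Lemma~\ref{lem:cycle}(b) gives
\[
v(P)\le\Psi(\bar x,H^{-1})\le\frac{R^2}{2s^2}+\frac12\ln\det(s^2H)\le\left(\frac12+\ln3\right)N<1.6N.
\]
Hence $v(P)$ is finite and the ellipsoid computed in step 2 has $\Psi(z,\Sigma)<2N$. This contradicts the stop.
\end{proof}

\subsection{Bounding the number of cycles}

A new cycle starts only after $N$ dilations. The next lemma is the only place in the analysis of Reduce where the modulus is used. Define
\begin{equation}\label{def:Q}
Q(R,\Delta):=\sum_{k=1}^n\log_2^+\frac{12\,e_k(\omega,R)}\Delta.
\end{equation}

\begin{lemma}\label{lem:dil}
If a cycle with parameter $N$ performs $N$ dilations, then $N\le2Q(R,\Delta)$.
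\end{lemma}

\begin{proof}
Consider one dilation, and set $a=\xi/\inner\xi d$. If $\omega(u)\le\delta$, then \eqref{eq:breg}, Lemma~\ref{lem:cycle}(c), the subgradient inequality at $x^+$, and \eqref{eq:gapd} give
\begin{align*}
\delta&\ge f(x+u)-f(x)-\inner{f'(x)}u\\
&\ge\left[f(x^+)-f(x)-\inner{f'(x)}d\right]+\inner\xi{u-d}>\delta+\inner\xi{u-d}.
\end{align*}
Since $\omega$ is even, it follows that
\begin{equation}\label{eq:polar}
|\inner au|\le1\qquad\mbox{whenever }\omega(u)\le\delta.
\end{equation}
Moreover, $1=\inner ad\le\|a\|_{H^{-1}}\|d\|_H\le\alpha\|a\|_{H^{-1}}$. So the matrix added in \eqref{eq:dil}, which equals $8aa^T/\|a\|_{H^{-1}}^2$, is bounded above by $8\alpha^2aa^T$.

Let $A$ be the $n\times N$ matrix whose columns are the vectors $a$ of the $N$ dilations. Write $\sigma_i=\sigma_i(A)$ and $\gamma=RN^{-3/2}$. Since $8\alpha^2s^2\le\gamma^2$, Lemma~\ref{lem:cycle}(b) gives
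\begin{equation}\label{eq:det}
9^N\le\det(I+\gamma^2AA^T)=\prod_{i=1}^N(1+\gamma^2\sigma_i^2).
\end{equation}

We now bound the singular values. Fix $k\le N$, let ${\cal V}$ attain the minimum in \eqref{def:ek}, and let $\Pi$ be the orthogonal projector onto ${\cal V}$. Set $\theta=\max\{1,e_k/(k\delta)\}$. If $u\in{\cal V}$ and $\|u\|\le Rk^{-3/2}/\theta$, then
\[
\omega(u)\le\frac{\omega(\theta u)}\theta\le\frac{e_k}{k\theta}\le\delta.
\]
By \eqref{eq:polar}, every column of $\Pi A$ therefore has norm at most $\theta k^{3/2}/R$. The matrix $A-\Pi A$ has rank less than $k$, so the Eckart--Young theorem yields
\[
k\,\sigma_{2k-1}^2\le\sum_{i\ge k}\sigma_i^2\le\|\Pi A\|_F^2\le\frac{N\theta^2k^3}{R^2}.
\]
Using $N\delta=\Delta/12$, we conclude that
\[
\gamma\sigma_{2k}\le\gamma\sigma_{2k-1}\le\frac{k\theta}N\le\max\left\{1,\frac{12e_k}\Delta\right\}.
\]
Substituting this into \eqref{eq:det} gives $9^N\le2^N\prod_{k\ge1}\max\{1,12e_k/\Delta\}^4$. Thus $N\log_2(9/2)\le4Q(R,\Delta)$, and the lemma follows because $\log_2(9/2)>2$.
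\end{proof}

\begin{prop}\label{prop:reduce}
Reduce$(c,R,y,\Delta)$ stops after at most $70+280\,Q(R,\Delta)$ oracle calls. Its output lies in $\dom h\cap B(c,3R)$ and satisfies \eqref{eq:post}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:dil}, the parameter $N$ never exceeds $\max\{1,4Q(R,\Delta)\}$. Since $N$ doubles from one cycle to the next, its values sum to at most twice this number. The proposition now follows from Lemmas~\ref{lem:cycle} and~\ref{lem:cert}.
\end{proof}

The upper bound follows by summing over the calls to Reduce.

\medskip\noindent\textbf{Proof of Theorem \ref{thm:upper}:}
a) By (A1), the minimum of $\phi$ over $B(x_0,R)$ is $\phi_*$, and $\phi(x_0)-\phi_*\le\Delta_0\le2^J\eps$. If $\phi(y)-\phi_*\le2^j\eps$ before the call with index $j$, then \eqref{eq:post} gives $\phi(y)-\phi_*\le2^{j-1}\eps$ after it. Hence the output is an $\eps$-solution. Let $L_k=\log_2^+(12e_k/\eps)$. By Proposition~\ref{prop:reduce}, the number of oracle calls is at most
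\[
1+70J+280\sum_{k=1}^n\sum_{j\ge1}\max\{L_k-j,0\}\le1+70J+140\sum_{k=1}^nL_k^2.
\]

b) Let $h\equiv0$, and let $x^*\in X^*\cap B(x_0,R)$. Inequality \eqref{eq:mod} at $x^*$ gives $f(x_0)-\phi_*\le e_1$. For $\|u\|\le R$, inequality \eqref{eq:breg} gives $\phi_*\le f(x_0)+\inner{f'(x_0)}u+e_1$. Thus $\Delta_0\le2e_1$. If $J\ge1$, then $J\le\log_2(4e_1/\eps)\le L_1$, and so $J\le L_1^2\le\Lambda(\eps)$. The statement follows from a). \hfill$\square$

\section{Proof of Theorem \ref{thm:lower} and Corollary \ref{cor:opt}}\label{sec:lower}

Let $\omega$ be admissible, fix $k$ with $e_k>0$, and set
\[
\delta:=\frac{e_k}{2k},\qquad m:=\lceil k/2\rceil.
\]
The first lemma extracts from $\omega$ a family of directions in which $f$ may bend sharply and whose signs can be prescribed freely. Its selection argument is classical in restricted invertibility \cite{BT}. It uses the Sauer--Shelah lemma \cite{Sauer}: if a subset of $\{\pm1\}^k$ has more than $\sum_{i<m}\binom ki$ elements, then its projection onto some set of $m$ coordinates is all of $\{\pm1\}^m$.

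\begin{lemma}\label{lem:dirs}
There exist $a_1,\ldots,a_m\in\R^n$ such that:
\begin{itemize}
\item[a)] $\omega(d)\ge\delta\min\{t,t^2/4\}$ for every $d$, where $t=\max_{i\le m}|\inner{a_i}d|$;
\item[b)] for every $\vartheta\in\{\pm1\}^m$, there is $u$ with $\|u\|\le R$ and $\vartheta_i\inner{a_i}u=-k/2$ for all $i\le m$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $K=\{d:\omega(d)\le\delta\}$ is a closed convex symmetric neighborhood of the origin. Hence its polar $K^\circ=\{a:|\inner ad|\le1\ \forall d\in K\}$ is compact. Let $\rho=Rk^{-3/2}$, and let ${\cal W}$ be a subspace of dimension less than $k$. By \eqref{def:ek}, some $d\in{\cal W}^\perp$ with $\|d\|\le\rho$ lies outside $K$. By separation, some $a\in K^\circ$ has $\inner ad>1$, and therefore $\mathrm{dist}(a,{\cal W})>1/\rho$.

It follows that $K^\circ$ contains $k$ linearly independent vectors. Choose $a_1,\ldots,a_k\in K^\circ$ spanning a parallelepiped of maximal $k$-dimensional volume. Each $a_i$ then maximizes, over $K^\circ$, the distance from the span of the other vectors, so this distance exceeds $1/\rho$. Consequently there are $u_1,\ldots,u_k$ with $\|u_i\|\le\rho$, $\inner{a_i}{u_i}=1$, and $\inner{a_j}{u_i}=0$ for $j\ne i$.

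The average of $\|\sum_i\vartheta_iu_i\|^2$ over $\vartheta\in\{\pm1\}^k$ is at most $k\rho^2=R^2/k^2$. By Markov's inequality, at least three quarters of the sign vectors satisfy $\|\sum_i\vartheta_iu_i\|\le2R/k$. Since $\sum_{i<m}\binom ki\le2^{k-1}$, these sign vectors realize every pattern on some set of $m$ coordinates, which we relabel as $1,\ldots,m$. Statement b) follows by extending a given pattern to such a sign vector and taking $u=-(k/2)\sum_{i=1}^k\vartheta_iu_i$.

To prove a), let $0<\tau<t$. Then $d/\tau\notin K$, that is, $\omega(d/\tau)>\delta$. If $\tau\ge1$, convexity gives $\omega(d)\ge\tau\delta$. If $\tau<1$, admissibility gives $\omega(d)\ge\tau^2\delta/4$. Letting $\tau\uparrow t$ completes the proof.
\end{proof}

The hard function will be a smoothed maximum of affine functions. Define
\[
\Theta(a,b):=b+w(a-b),\qquad
w(r):=\begin{cases}r,&r\ge0,\\(e^{4r}-1)/4,&r\le0.\end{cases}
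\]
The asymmetry of $\Theta$ serves two purposes. The linear branch hides the second argument completely. The exponential branch keeps the curvature from accumulating when $\Theta$ is iterated.

\begin{lemma}\label{lem:smooth}
Given affine functions $l_0,\ldots,l_m$, let $F_m=l_m$ and $F_i=\Theta(l_i,F_{i+1})$ for $i<m$. Then:
\begin{itemize}
\item[a)] each $F_i$ is convex and continuously differentiable, $l_i\le F_i\le\max_{j\ge i}l_j$, and $F_0\ge l_m-m/4$;
\item[b)] if $l_i(x)\ge l_j(x)$ for all $j>i$, then $F_0(x)$ and $\nabla F_0(x)$ are determined by $x$ and $l_0,\ldots,l_i$;
\item[c)] if $|\inner{\nabla l_i}d|\le t$ for all $i$, then $F_0(x+d)+F_0(x-d)-2F_0(x)\le\min\{2t,16t^2\}$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The function $w$ is convex, with $w'(r)=\min\{1,e^{4r}\}$. So $\Theta$ is convex, continuously differentiable, and nondecreasing in both arguments. Also $\max\{a,b-1/4\}\le\Theta(a,b)\le\max\{a,b\}$. The statement follows by backward induction.

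b) The case $i=m$ is trivial. For $i<m$, statement a) gives $F_{i+1}(x)\le l_i(x)$. When $a\ge b$, the value of $\Theta$ at $(a,b)$ is $a$ and its gradient is $(1,0)$. Hence $F_i(x)=l_i(x)$ and $\nabla F_i(x)=\nabla l_i$. The chain rule now determines the values and gradients of $F_{i-1},\ldots,F_0$ at $x$.

c) Restrict all functions to the line $\tau\mapsto x+\tau d$. We show by backward induction that $F_i'$ is Lipschitz, $|F_i'|\le t$, and $F_i''\le16t^2$ almost everywhere. This is clear for $i=m$. For $i<m$, let $\pi=w'(l_i-F_{i+1})\in(0,1]$. Then
\[
F_i'=\pi l_i'+(1-\pi)F_{i+1}',
\]
so $|F_i'|\le t$. The function $\ln\pi=\min\{0,4(l_i-F_{i+1})\}$ is $8t$-Lipschitz, so $\pi$ and $F_i'$ are Lipschitz and $|\pi'|\le8t\pi$ almost everywhere. Therefore
\[
F_i''=(1-\pi)F_{i+1}''+\pi'\,(l_i'-F_{i+1}')\le16t^2(1-\pi)+16t^2\pi=16t^2.
\]
The two bounds on the derivatives of $F_0$ give the two bounds in c).
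\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:lower}:}
There is nothing to prove if $e_k=0$. Otherwise, consider a deterministic method with $T<k/2$ calls, so that $T\le m-1$. By adding dummy calls, we may assume that it queries $x_1,\ldots,x_{m-1}$ and outputs $x_m$. We construct $f=(\delta/64)F_0$, with $F_0$ as in Lemma~\ref{lem:smooth} and $l_0\equiv-k/2$, while the method runs.

When $x_i$ is produced, choose among the vectors of Lemma~\ref{lem:dirs} that are still unused one, say $a$, that maximizes $|\inner a{x_i-x_0}|$. Set $l_i=\pm\inner a{\cdot-x_0}$, with the sign that makes $l_i(x_i)\ge0$. Whatever is chosen later, $l_i(x_i)\ge l_j(x_i)$ for all $j>i$. By Lemma~\ref{lem:smooth}(b), the value and gradient of $f$ at $x_i$ are already determined. We can therefore answer the call consistently with the final function.

By Lemma~\ref{lem:smooth}(c) and Lemma~\ref{lem:dirs}(a), the second difference of $f$ with step $d$ is at most
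\[
\frac\delta{64}\min\{2t,16t^2\}\le\delta\min\left\{t,\frac{t^2}4\right\}\le\omega(d).
\]
Thus $f\in{\cal F}(\omega)$. By Lemma~\ref{lem:dirs}(b), there is $x^*\in B(x_0,R)$ with $l_i(x^*)=-k/2$ for all $i$. Lemma~\ref{lem:smooth}(a) then shows that $x^*$ minimizes $F_0$, with value $-k/2$, and that $F_0(x_m)\ge-m/4\ge-k/4$. Hence
\[
f(x_m)-f(x^*)\ge\frac\delta{64}\cdot\frac k4=\frac{e_k}{512}.\tag*{$\square$}
\]

\noindent\textbf{Proof of Corollary \ref{cor:opt}:}
a) Apply Theorem~\ref{thm:lower} with $T=\lceil k/2\rceil-1$ to obtain
\begin{equation}\label{eq:ekA}
e_k\le512A(2/k)^p.
\end{equation}
By \eqref{eq:int}, $\Lambda(\eps)\le10p^2(6144A/\eps)^{1/p}$. The statement follows from Theorem~\ref{thm:upper}(b).

b) If the $k$-th term of $\Lambda(\eps)$ is nonzero, then $e_k>\eps/12$, and Theorem~\ref{thm:lower} gives $T^*(\eps/6144)\ge k/2$. So at most $2T^*(\eps/6144)$ terms are nonzero. By \eqref{eq:mono}, none exceeds the first. Theorem~\ref{thm:upper}(b) gives the result.

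c) The first inequality follows from \eqref{eq:ekA}. For the second, let $A'=\sup_kk^pe_k$. By Theorem~\ref{thm:upper}(b) and \eqref{eq:int}, SDB makes at most $1+1050p^2(12A'/\eps)^{1/p}$ calls. Hence $\Err_T\le12A'\,(1050p^2/(T-1))^p$ for $T\ge2$. For $T\le1$, returning $x_0$ shows that $\Err_T\le e_1\le A'$. \hfill$\square$

\section{A variant for the case where $\phi_*$ is known}\label{sec:star}

In this section, as for the method Ad-GPB* of \cite{MZ}, the optimal value $\phi_*$ is given and no radius $R$ is available. We assume that $\phi(x_0)-\phi_*>\eps$. The variant below moves the prox center to the incumbent and adjusts the radius as it runs.

\algrule
\noindent $y=\mathrm{SDB}^*(x_0,\eps)$
\algrule
\begin{itemize}
\item[0.] let $R_0$ be the distance from $x_0$ to $\{u:\ell_\phi(u;x_0)\le\phi_*\}$, and let $J=\lceil\log_2((\phi(x_0)-\phi_*)/\eps)\rceil$; set $(y,R,j)=(x_0,R_0,J)$;
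\item[1.] set $y\leftarrow\mathrm{Reduce}(y,R,y,2^j\eps)$;
\item[2.] \textbf{if} $\phi(y)-\phi_*\le2^{j-1}\eps$, set $(R,j)\leftarrow(R/2,j-1)$; \textbf{else} set $R\leftarrow2R$;
\item[3.] \textbf{if} $j=0$, output $y$ and \textbf{stop}; \textbf{else} go to step 1.
\end{itemize}
\algrule

\begin{theorem}\label{thm:star}
Let $f\in{\cal F}(\omega)$, define $D_j:=\sup\{\mathrm{dist}(x,X^*):\phi(x)-\phi_*\le2^j\eps\}$, and assume that $D_J<\infty$. Then SDB$^*$ outputs an $\eps$-solution after at most
\[
1+70\left(2J+\log_2\frac{D_J}{R_0}\right)+140\sum_{j=1}^J\sum_{k=1}^n\left[\log_2^+\frac{24\,e_k(\omega,2D_j)}{2^j\eps}\right]^2
\]
oracle calls.
\end{theorem}

\begin{proof}
The set in step 0 is closed, contains $X^*$, and does not contain $x_0$. Hence $0<R_0\le D_J$. By induction, $\phi(y)-\phi_*\le2^j\eps$ whenever step 1 begins, so the output is an $\eps$-solution. If $R\ge D_j$, then $B(y,R)$ meets $X^*$, and \eqref{eq:post} shows that the test in step 2 succeeds. Thus $R$ is doubled only when $R<D_j$.

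Taking the midpoint of a point and its projection onto $X^*$ shows that $D_{j-1}\ge D_j/2$. It follows by induction that every radius used with index $j$ is at most $2D_j$. The radius is halved $J-1$ times before the last call to Reduce and never exceeds $2D_J$. So it is doubled at most $J+\log_2(D_J/R_0)$ times, and Reduce is called at most $2J+\log_2(D_J/R_0)$ times.

The radii used with index $j$, listed in reverse order, are at most $2D_j,D_j,D_j/2,\ldots$. By \eqref{eq:mono} and \eqref{def:Q}, the corresponding values of $Q$ sum to at most
\[
\sum_{k=1}^n\sum_{i\ge1}\log_2^+\frac{24\,e_k(\omega,2D_j)}{2^i\,2^j\eps}\le\frac12\sum_{k=1}^n\left[\log_2^+\frac{24\,e_k(\omega,2D_j)}{2^j\eps}\right]^2.
\]
Proposition~\ref{prop:reduce} completes the proof.
\end{proof}

Suppose, for instance, that $\phi(x)-\phi_*\ge(\mu/2)\,\mathrm{dist}(x,X^*)^2$ for some unknown $\mu>0$. Then $D_j^2\le2^{j+1}\eps/\mu$. For hybrid problems, \eqref{eq:int} shows that the double sum in Theorem~\ref{thm:star} is ${\cal O}(M_f^2/(\mu\eps)+J\sqrt{L_f/\mu})$. For sums of functions of linear forms, \eqref{eq:erm} shows that it is ${\cal O}(S/\sqrt{\mu\eps})$. The latter case includes linear support vector machines, for which the bundle method of \cite{Teo} has the guarantee ${\cal O}(1/(\mu\eps))$.

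\section{Concluding remarks}\label{sec:conc}

We have shown that the polynomial rates attainable for convex functions with a given admissible modulus are determined by the numbers $e_k$ in \eqref{def:ek}. One bundle method attains all of these rates without knowing the modulus.

The results concern oracle complexity. SDB solves a log-determinant program in place of the closed-form two-cut subproblem of \cite{MZ}, and it may evaluate $f$ outside $\dom h$. It is therefore aimed at problems with expensive oracles, and we have not tested it numerically.

Three questions remain open. First, in fixed dimension our bound is of order $n\log^2(1/\eps)$, whereas optimal cutting-plane methods need only order $n\log(1/\eps)$ calls. The extra factor arises because the cuts and the metric are discarded whenever $\Delta$ is halved, and it would be interesting to remove it. Second, our lower bound covers deterministic methods only. Third, we do not know whether the same rates can be reached with subproblems as cheap as those of the two-cut scheme.

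\end{document}
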